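# Brauer theory for restricted Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be any finite-dimensional restricted Lie algebra over an algebraically closed field. We construct Brauer characters for $L$ with values in the $\ell$-adic cohomology of the variety $\{t\in L: t^{[p]}=t\}$. We prove that they identify the Grothendieck ring of restricted modules, with $\overline{\mathbb Q}_\ell$-coefficients, with this cohomology ring. In particular, the number of simple restricted modules is the Euler characteristic of this variety. The count extends to every $p$-character, using Artin–Schreier coefficients. Projective modules correspond to cohomology with compact support, which gives a formula for the number of blocks. The Cartan matrix of every block is positive of rank one, which answers a question of Feldvoss, Siciliano and Weigel. As an application we count simple modules, and blocks for nilpotent $p$-characters, for the Lie algebras of simply connected semisimple groups in all characteristics.

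## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $L$ be a finite-dimensional restricted Lie algebra over $k$. Every simple $L$-module is a module for one of the reduced enveloping algebras
$$u_\chi(L)=U(L)/(x^p-x^{[p]}-\chi(x)^p : x\in L),\qquad \chi\in L^*.$$
Put $u(L)=u_0(L)$. Let $s(L,\chi)$ be the number of simple $u_\chi(L)$-modules, and $b(L,\chi)$ the number of blocks.

Feldvoss, Siciliano and Weigel [FSW1, FSW2] carried several theorems of the modular representation theory of finite groups over to restricted Lie algebras. The most basic theorem of that theory is Brauer's: the irreducible Brauer characters form a basis of the class functions on $p$-regular elements. We prove its counterpart for all $L$, $p$ and $\chi$.

### Previous results

- For solvable $L$, one has $s(L,\chi)\le p^{\mathrm{MT}(L)}$, where $\mathrm{MT}(L)$ is the largest dimension of a torus [FSW2].
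- For Lie algebras of simply connected semisimple groups with $p$ greater than the Coxeter number, Bezrukavnikov, Mirković and Rumynin proved Lusztig's conjecture counting the simple modules in a regular block by Springer fibres [BMR]. Singular blocks are treated in [BMR2], also under restrictions on $p$.
- For reductive groups under the standard hypotheses, Brown and Gordon determined the blocks, proving a conjecture of Humphreys [BG]. Westaway extended this to some bad primes [We].
- For $p>\dim L$, Shi recently reduced the classification of simple modules to the reductive case [Sh].
- For Lie algebras of Cartan type there are results for particular families and characters, such as [Ch, HN]. See the survey [BF].

To my knowledge, no formula for $s(L,\chi)$ or $b(L,\chi)$ was known for general $L$.

### Results

Fix a prime $\ell\ne p$ and a trivialization of the Tate twist. Put $\Lambda=\overline{\mathbb Q}_\ell$ and fix a primitive $p$-th root of unity $\zeta\in\Lambda$. Cohomology has coefficients in $\Lambda$, and all Grothendieck groups and $K$-groups are tensored with $\Lambda$. Let $R(L,\chi)$ be the Grothendieck group of finite-dimensional $u_\chi(L)$-modules, and put $R(L)=R(L,0)$.

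The *toral variety* of $L$ and its Artin–Schreier cover are
$$\mathcal T=\{t\in L: t^{[p]}=t\},\qquad \mathcal T_\chi=\{(t,c)\in\mathcal T\times\mathbb A^1: c^p-c=\chi(t)^p\}.$$
They are smooth and affine, and usually disconnected. Let $\delta(t,c)=(t,c+1)$. Let $\mathcal L_\chi$ be the rank one local system on $\mathcal T$ given by the $\zeta^{-1}$-eigensheaf of $\delta^*$ on the direct image of $\Lambda_{\mathcal T_\chi}$. The substitution $c\mapsto c-\chi(t)$ shows that $\mathcal L_\chi=\chi^*\mathcal L$ for a fixed nontrivial Artin–Schreier sheaf $\mathcal L$ on $\mathbb A^1$.

For a $u_\chi(L)$-module $M$ and $j\in\mathbb F_p$, the eigenspaces $\ker(t-c-j)\subseteq M$ form a vector bundle $M_j$ on $\mathcal T_\chi$. The *Brauer character* of $M$ is
$$\mathrm{Br}(M)=\sum_{j\in\mathbb F_p}\zeta^j\,\mathrm{ch}(M_j)\ \in\ H^*(\mathcal T,\mathcal L_\chi)\subseteq H^*(\mathcal T_\chi).$$
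For $\chi=0$ we set $c=0$ and work on $\mathcal T$ itself.

**Theorem A.** *The map $\mathrm{Br}:R(L,\chi)\to H^*(\mathcal T,\mathcal L_\chi)$ is an isomorphism, and for $\chi=0$ it is a ring isomorphism. In particular the odd cohomology vanishes, and*
$$s(L,\chi)=\dim H^*(\mathcal T,\mathcal L_\chi)=\sum_i(-1)^i\dim H^i_c(\mathcal T,\mathcal L_\chi).$$

**Corollary B.**

1. *Suppose that $k=\overline{\mathbb F}_q$ and that $L$, $\chi$ and the simple $u_\chi(L)$-modules are defined over $\mathbb F_q$. There is a polynomial $f$ with nonnegative integer coefficients such that $f(1)=s(L,\chi)$ and*
$$\sum_{t\in\mathcal T(\mathbb F_{q^m})}\zeta^{\mathrm{Tr}_{\mathbb F_{q^m}/\mathbb F_p}\chi(t)}=f(q^m)\qquad\text{for all }m\ge1.$$
2. *Let $\sigma$ be a restricted automorphism of $L$, of finite order prime to $p$, that fixes $\chi$. The number of $\sigma$-stable simple $u_\chi(L)$-modules is $s(L^\sigma,\chi|_{L^\sigma})$.*
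3. *$s(L,0)\equiv1\pmod{p-1}$.*

Part 2 is a numerical analogue of the Glauberman correspondence. The next two theorems concern projective modules.

**Theorem C.** *Over any field of characteristic $p$, let $B$ be a block of $u_\chi(L)$, and let $P,P'$ be indecomposable projective $B$-modules. Then*
$$\dim\mathrm{Hom}_L(P,P')=\frac{\dim P\cdot\dim P'}{\dim B}.$$

So every simple module in the principal block of $u(L)$ is a composition factor of the projective cover of the trivial module. This answers the Question in [FSW1, §5], which was posed for solvable $L$. Bellamy and Thiel proved the rank one property for certain Frobenius extensions under a Gorenstein hypothesis on the centre [BT]. We use only normality of the centre.

**Theorem D.** *The Brauer characters of the projective $u_\chi(L)$-modules span the image of $H^*_c(\mathcal T,\mathcal L_\chi)\to H^*(\mathcal T,\mathcal L_\chi)$. Consequently*
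$$b(L,\chi)=\sum_{C}\operatorname{rank}\Big(H_c^{\dim C}(C,\mathcal L_\chi)\to H^{\dim C}(C,\mathcal L_\chi)\Big),$$
*where $C$ runs over the connected components of $\mathcal T$.*

Finally, let $\mathbf G$ be a connected reductive group with simply connected derived group. Let $\mathfrak g$ be its Lie algebra, $\mathbf T$ a maximal torus with Lie algebra $\mathfrak t$, and $W$ the Weyl group. For $\chi\in\mathfrak g^*$, let $\mathcal B_\chi$ be the variety of Borel subgroups whose unipotent radical has Lie algebra killed by $\chi$. Its cohomology carries the Springer action of $W$, recalled in §7.

**Theorem E.** *For every $p$ and every $\chi\in\mathfrak g^*$,*
$$s(\mathfrak g,\chi)=\frac1{|W|}\sum_{w\in W}p^{\dim\mathfrak t^w}\operatorname{tr}\big(w,H^*(\mathcal B_\chi)\big).$$
*If $\chi$ vanishes on a Borel subalgebra, then $b(\mathfrak g,\chi)$ is the number of $W$-orbits on $X^*(\mathbf T)/pX^*(\mathbf T)$.*

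Thus the Springer-theoretic count of simple modules, summed over blocks, and the number of blocks predicted by Humphreys are valid for all primes, including the bad ones.

Feldvoss conjectured that $s(L,\chi)\le p^{\mathrm{MT}(L)}$ for all $L$ (see [FSW2]). Theorem A turns this into a bound on Betti numbers, but we do not prove that bound.

**Example.** Let $L$ be the Witt algebra $\mathrm{Der}\,k[X]/(X^p)$, with $p>3$. A nonzero element $g\partial$ with $g=\sum a_iX^i$ is toral exactly when the coefficient of $X^{p-1}$ in $g^{p-1}$ is $1$. The part with $a_0\neq0$ is $\mathbb G_m\times\mathbb A^{p-2}$, and the part with $a_0=0$ consists of $p-1$ copies of $\mathbb A^{p-2}$. Hence
$$f(q)=1+(p-2)q^{p-2}+q^{p-1}\ \text{ for }\chi=0,\qquad f(q)=1+(p-2)q^{p-2}\ \text{ for }\chi=a_0 .$$
We recover Chang's counts $p$ and $p-1$ [Ch]. In both cases only the component $\{0\}$ has middle cohomology, so there is a single block.

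## 2. Preliminaries

Varieties need not be connected. Let $G$ be the finite group scheme of height at most one with Lie algebra $L$. It has order $|G|=p^{\dim L}$, its coordinate ring is $k[G]=u(L)^*$, and its representations are the restricted modules. Give $\mathcal T$ the scheme structure defined by $t^{[p]}=t$. Then $\mathcal T(A)=\mathrm{Hom}(\mu_{p,A},G_A)$ for every commutative $k$-algebra $A$ [SGA3, VII$_A$, §7], and $G$ acts on $\mathcal T$ by conjugation.

**Lemma 2.1** (cf. [FV]). *The scheme $\mathcal T$ is smooth, with tangent space $[t,L]$ at $t$.*

*Proof.* Let $x\in L\otimes A$ be toral modulo an ideal $I$ with $I^2=0$. Then $\varepsilon=x^{[p]}-x$ lies in $L\otimes I$, commutes with $x$, and satisfies $\varepsilon^{[p]}=0$. So $x+\varepsilon$ is toral, which proves smoothness. By Jacobson's formula, the tangent space is $\{y:(\operatorname{ad}t)^{p-1}y=y\}=[t,L]$. ∎

**Reduction to $\chi=0$.** Let $\tilde L=L\oplus kz$, with $z$ central and
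$$(x+az)^{[p]}=x^{[p]}+(\chi(x)^p+a^p)z .$$
The eigenvalues $b\in\mathbb F_p$ of $z$ give a decomposition $u(\tilde L)=\prod_b u_{b\chi}(L)$. The map $(t,c)\mapsto t-cz$ identifies $\mathcal T_\chi$ with the toral variety of $\tilde L$.

If $z$ acts on $M$ by $b$, then $\delta^*M_j=M_{j+b}$. So the Brauer character for $\tilde L$ maps the summand $R(L,b\chi)$ into the $\zeta^{-b}$-eigenspace of $\delta^*$. For $b=1$ it is the map defined in §1.

Therefore Theorem A and the first assertion of Theorem D for $(L,\chi)$ follow from the same statements for $(\tilde L,0)$. In proving them we assume $\chi=0$.

## 3. The K-theory of the toral variety

For a restricted module $M$ put $\beta(M)=\sum_j\zeta^j[M_j]\in K_0(\mathcal T)$. This defines a ring homomorphism $\beta:R(L)\to K_0(\mathcal T)$.

**Proposition 3.1.** *For every smooth affine variety $Y$, the map*
$$\beta_Y:R(L)\otimes K_*(Y)\to K_*(\mathcal T\times Y),\qquad [M]\otimes y\mapsto\beta(M)\times y,$$
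*is an isomorphism.*

The proof follows the method of the decomposition theorem of Vezzosi and Vistoli for actions with finite stabilizers [VV]. We give it directly because we need the explicit map.

Choose a faithful restricted module $V$ of dimension $n$. Then $G$ is a subgroup of the Frobenius kernel $H_1$ of $H=\mathrm{GL}(V)$. We use the following theorems of Thomason.

**(K1)** [T1] For a linear algebraic group acting on a smooth quasi-projective variety, equivariant vector bundles and equivariant coherent sheaves have the same $K$-theory. This theory satisfies the projective bundle theorem and is invariant under torsors for vector bundles. These facts apply to $G$, because $G$-equivariant sheaves on $Z$ are $H$-equivariant sheaves on the smooth variety $H\times^GZ$.

**(K2)** [T2, Théorème 2.1 and §3] Let a diagonalizable group scheme $S$ act on a variety $X$. View a homomorphism $s:X^*(S)\to\Lambda^\times$ as a maximal ideal of $\Lambda[X^*(S)]$. Let $S_s\subseteq S$ be the subgroup with character group $X^*(S)/\ker s$. After localization at $s$, direct image from the fixed scheme $X^{S_s}$ is an isomorphism on the $K$-theory of equivariant coherent sheaves. If $X$ is smooth, then so is $X^{S_s}$, and restriction to it is also an isomorphism after localization.

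For a vector bundle $E$ of rank $m$ on $Z$, let $\mathcal D(E)\to Z$ be the bundle of ordered decompositions of the fibres into $m$ lines.

**Lemma 3.2.** *If $Z$ is a smooth affine $G$-variety and $E$ is equivariant, then pullback identifies $K^G_*(Z)$ with $K_*^G(\mathcal D(E))^{S_m}$. The same holds without $G$.*

*Proof.* The map from $\mathcal D(E)$ to the flag bundle of $E$ is an iterated torsor under vector bundles. Put $A_m=\Lambda[x_1^{\pm1},\dots,x_m^{\pm1}]$, with $x_i$ acting as the $i$-th tautological line bundle. By (K1),
$$K^G_*(\mathcal D(E))=K_*^G(Z)\otimes_{A_m^{S_m}}A_m,$$
compatibly with $S_m$. Now take invariants. ∎

**Lemma 3.3.** *For a smooth affine $G$-variety $Z$, the forgetful map $f:K_*^G(Z)\to K_*(Z)$ is surjective, and its kernel is killed by the class of the regular representation $k[G]$.*

*Proof.* Let $\mathrm{act},\mathrm{pr}:G\times Z\to Z$ be the action and the projection. The exact functor $g=\mathrm{act}_*\mathrm{pr}^*$ takes vector bundles to equivariant vector bundles. For equivariant $E$, the projection formula gives $gf(E)=k[G]\otimes E$.

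The ring $k[G]$ is local. A composition series of it by ideals filters the functor $fg$ with $|G|$ quotients, each equal to the identity functor. By additivity, $fg$ is multiplication by $|G|$. ∎

*Proof of Proposition 3.1.*

**Step 1: a twisting operator.** Let $G$ act trivially on $Y$. Equivariant coherent sheaves on $Y$ are finitely generated $u(L)\otimes k[Y]$-modules. Dévissage along the radical of $u(L)$ gives $K_*^G(Y)=R(L)\otimes K_*(Y)$.

Call an equivariant map $\tau:Z\to\mathcal T$ *inertial* if, for all $A$ and all $z\in Z(A)$, the homomorphism $\tau(z):\mu_{p,A}\to G_A$ fixes $z$. In this situation $\mu_p$ acts linearly on every equivariant bundle $E$ on $Z$. The weight spaces $E_j$ are equivariant subbundles, because $\tau$ is equivariant. The category of equivariant bundles is therefore a product of $p$ exact categories, and
$$\theta=\sum_j\zeta^j(\,\cdot\,)_j$$
is an automorphism of $K_*^G(Z)$. It commutes with pullback over $\mathcal T$, and $\theta(ab)=\theta(a)\theta(b)$ for $a\in K_0^G(Z)$.

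The projection $\mathcal T\times Y\to\mathcal T$ is inertial, and $\beta_Y$ is the composite
$$K_*^G(Y)\to K^G_*(\mathcal T\times Y)\xrightarrow{\theta}K^G_*(\mathcal T\times Y)\xrightarrow{f}K_*(\mathcal T\times Y).$$

**Step 2: the splitting principle.** Let $T\subset H$ be the diagonal torus, so that $\mathcal D=\mathcal D(V)=H/T$. Let $\mathcal I\subseteq\mathcal T\times\mathcal D$ be the scheme of pairs $(t,(V_1,\dots,V_n))$ such that $t$ preserves each line $V_i$. The eigenvalues of $t$ on the $V_i$ are locally constant with values in $\mathbb F_p$. Hence
$$\mathcal I=\coprod_{a\in\mathbb F_p^n}\mathcal D_a,\qquad \mathcal D_a\cong\Big\{(V_i)\in\mathcal D:\ \sum_i a_i\,\mathrm{pr}_{V_i}\in L\Big\}.$$

Consider the open and closed part of $\mathcal T$ on which the eigenvalue $j$ has multiplicity $\#\{i:a_i=j\}$ in $V$, for all $j$. Over it, $\mathcal D_a$ is the fibre product of the bundles of decompositions of the $p$ eigenbundles of $V$. So $\mathcal I$ is smooth and affine, and Lemma 3.2 gives
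$$K_*^G(\mathcal D\times Y)^{S_n}=K_*^G(Y),\qquad K_*(\mathcal I\times Y)^{S_n}=K_*(\mathcal T\times Y).$$

The map $\mathcal I\times Y\to\mathcal T$ is inertial. Define $\beta_a$ as the composite
$$K_*^G(\mathcal D\times Y)\xrightarrow{\mathrm{res}}K_*^G(\mathcal D_a\times Y)\xrightarrow{\theta}K_*^G(\mathcal D_a\times Y)\xrightarrow{f}K_*(\mathcal D_a\times Y).$$
The map $(\beta_a)_a$ to $K_*(\mathcal I\times Y)$ is $S_n$-equivariant and induces $\beta_Y$ on invariants. It suffices to prove that $(\beta_a)_a$ is bijective.

**Step 3: localization.** The quotient $X=G\backslash H$ is a smooth affine $T$-variety, and $K_*^G(\mathcal D\times Y)=K_*^T(X\times Y)$. This is a module over $A_n=\Lambda[X^*(T)]$, where $x_i$ acts as $[V_i]$. Maximal ideals of $A_n$ are points $s\in(\Lambda^\times)^n$.

The stabilizers $T\cap h^{-1}Gh$ lie in $T\cap H_1=\mu_p^n$. If $s^p\ne1$, then $T_s\not\subseteq\mu_p^n$, so $K_0^T(X)_s=0$ by (K2). The image of $A_n$ in $K_0^T(X)=K_0^G(\mathcal D)$ is therefore Artinian. Every $K_0^G(\mathcal D)$-module is then the direct sum of its localizations at the points $\zeta^a=(\zeta^{a_1},\dots,\zeta^{a_n})$.

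For $s=\zeta^a$, the group $T_s$ is the image of $a:\mu_p\to T$. The preimage in $H$ of its fixed scheme in $X$ is $\{h: h\,a(\mu_p)h^{-1}\subseteq G\}$. This is also the preimage of $\mathcal D_a$. By (K2), restriction to $\mathcal D_a\times Y$ is an isomorphism on the summands at $\zeta^a$.

On $\mathcal D_a$ we have $\theta(x_i)=\zeta^{a_i}x_i$. Thus $\theta$ maps the summand at $\zeta^{a'}$ isomorphically onto the summand at $\zeta^{a'-a}$.

**Step 4: the summand at $1$.** The elements $x_i-1$ are nilpotent in the ordinary group $K_0(\mathcal D_a\times Y)$. So $f$ kills every summand except the one at $1$.

By the PBW theorem, $k[H_1]$ is a direct sum of $p^{n^2}/|G|$ copies of $k[G]$ under left translation by $G$. The embedding $H_1\subset\mathrm{End}(V)=V^{\oplus n}$ gives a $G$-stable filtration of $k[H_1]$ by degree. The associated graded module is the symmetric algebra of $(V^*)^{\oplus n}$ modulo $p$-th powers of linear forms. Hence in $K_0^G(\mathcal D)$,
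$$[k[G]]=\frac{|G|}{p^{n^2}}\prod_{i=1}^n\big(1+x_i^{-1}+\dots+x_i^{1-p}\big)^n .$$
This Laurent polynomial is nonzero at $1$. By Lemma 3.3, $f$ maps the summand at $1$ isomorphically onto $K_*(\mathcal D_a\times Y)$.

So $\beta_a$ is an isomorphism on the summand at $\zeta^a$ and is zero on all other summands. Thus $(\beta_a)_a$ is bijective. ∎

## 4. Proofs of Theorem A and Corollary B

We use Voevodsky's category $DM_{gm}(k,\mathbb Q)$ and the following standard facts [CD1, §§14–16], [CD2, §7.2].

- It is a rigid tensor triangulated category. It is generated as a thick subcategory by the Tate twists of the motives $M(Y)$ of smooth affine varieties.
- For smooth $Y$ put $H^{i,j}(Y)=\mathrm{Hom}(M(Y),\mathbb Q(j)[i])$. The Chern character is a multiplicative isomorphism $K_m(Y)\cong\bigoplus_jH^{2j-m,j}(Y)\otimes\Lambda$, both sides being zero for $m<0$. Also $H^{2j,j}(Y)=CH^j(Y)_{\mathbb Q}$.
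- There is an $\ell$-adic realization functor that computes étale cohomology and induces the cycle class map.

The principle that a Künneth formula forces a motive to be of Tate type is taken from Totaro [To].

**Proposition 4.1.** *The rational motive of $\mathcal T$ is a finite direct sum of motives $\mathbb Q(d)[2d]$. The cycle class map $CH^*(\mathcal T)\otimes\Lambda\to H^*(\mathcal T)$ is an isomorphism.*

*Proof.* Taking $Y$ to be a point in Proposition 3.1 shows that $\beta$ is an isomorphism. Hence $CH^*(\mathcal T)_{\mathbb Q}$ has a finite homogeneous basis $\alpha_r\in CH^{d_r}(\mathcal T)_{\mathbb Q}$. This basis defines a morphism
$$\varphi:M(\mathcal T)\to\bigoplus_r\mathbb Q(d_r)[2d_r].$$

For a general smooth affine $Y$, Proposition 3.1 now says that the external product $K_0(\mathcal T)\otimes K_*(Y)\to K_*(\mathcal T\times Y)$ is bijective. Applying the Chern character, external product with the $\alpha_r$ gives isomorphisms
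$$\bigoplus_rH^{i-2d_r,\,j-d_r}(Y)\cong H^{i,j}(\mathcal T\times Y)\qquad(i,j\in\mathbb Z).$$
So the cone $C$ of $\varphi$ satisfies
$$\mathrm{Hom}\big(M(Y)(-j)[-i],C^\vee\big)=\mathrm{Hom}\big(C\otimes M(Y),\mathbb Q(j)[i]\big)=0$$
for all $Y,i,j$. Therefore $C^\vee=0$ and $\varphi$ is an isomorphism. Its $\ell$-adic realization says that the classes of the $\alpha_r$ form a basis of $H^*(\mathcal T)$. ∎

*Proof of Theorem A.* The map $\mathrm{Br}$ is the composite of the ring isomorphisms
$$R(L)\xrightarrow{\ \beta\ }K_0(\mathcal T)\xrightarrow{\ \mathrm{ch}\ }CH^*(\mathcal T)\otimes\Lambda\longrightarrow H^*(\mathcal T).$$
The case of general $\chi$ follows from §2. The formula with compact supports follows from Poincaré duality, since $t\mapsto-t$ exchanges $\mathcal L_\chi$ and its dual. ∎

*Proof of Corollary B.* (1) By Theorem A, $H^{2i}(\mathcal T,\mathcal L_\chi)$ is spanned by linear combinations of classes $\mathrm{ch}_i(E)$, where the bundles $E$ are defined over $\mathbb F_q$. So Frobenius acts on it by $q^i$. Apply Poincaré duality to the union of the components of each given dimension, and use $t\mapsto -t$. This shows that Frobenius also acts on $H_c^{2i}(\mathcal T,\mathcal L_\chi)$ by $q^i$. The trace formula gives the claim with $f(X)=\sum_i\dim H_c^{2i}(\mathcal T,\mathcal L_\chi)X^i$.

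(2) Let $\mathrm{Lef}$ denote the Lefschetz number of an automorphism of finite order. On a smooth variety it is the same with or without compact supports. The number of $\sigma$-stable simple modules is the trace of $\sigma$ on $R(L,\chi)$. By Theorem A this trace is
$$\frac1p\sum_{j\in\mathbb F_p}\zeta^j\,\mathrm{Lef}(\sigma\delta^j,\mathcal T_\chi).$$
The automorphism $\sigma$ has order prime to $p$ and commutes with $\delta$, which has order $p$. The Deligne–Lusztig formula [DL, Theorem 3.2] gives $\mathrm{Lef}(\sigma\delta^j,\mathcal T_\chi)=\mathrm{Lef}(\delta^j,\mathcal T_\chi^\sigma)$. Since $\mathcal T_\chi^\sigma$ is the cover attached to $(L^\sigma,\chi|_{L^\sigma})$, Theorem A finishes the proof.

(3) The group $\mathbb F_p^\times$ acts freely on $\mathcal T\setminus\{0\}$ by scalars. By the same formula, its nonidentity elements have Lefschetz number zero. So $p-1$ divides the Euler characteristic of $\mathcal T\setminus\{0\}$. ∎

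## 5. Proof of Theorem C

In this section the ground field is arbitrary. Let $U=U(L)$, let $Z$ be its centre, and let $Z_p\subseteq Z$ be the $p$-centre. The ring $Z_p$ is a polynomial ring, and $U$ is free of finite rank over it.

The domain $Z$ is normal, by Zassenhaus [Za]. We recall the argument. Suppose $z=a/b$, with $a,b\in Z$, is integral over $Z$. Then $c\,U[z]\subseteq U$ for some nonzero $c\in Z$. If $0\ne a'\in U$ and $a'/b\in U[z]$, then $ca'^m\in b^mU$ for all $m$. So the symbol of $b$ divides the symbol of $a'$ in the factorial ring $\operatorname{gr}U$. Subtracting an element of $U$ from $a'/b$ then lowers the degree of the numerator. By induction, $z\in U$.

Let $(O,\mathfrak m)$ be the completion of $Z_p$ at the maximal ideal defined by $\chi$, and let $K$ be its fraction field. Then $Z\otimes_{Z_p}O=\prod_\alpha Z_\alpha$, where the $Z_\alpha$ are the completions of $Z$ at the maximal ideals over $\chi$. Each $Z_\alpha$ is a domain, because $Z$ is normal and excellent.

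Put $U_\alpha=U\otimes_ZZ_\alpha$ and $B_\alpha=U_\alpha/\mathfrak mU_\alpha$. The $U_\alpha$ are direct factors of $U\otimes_{Z_p}O$, so they are free over $O$, and $u_\chi(L)=\prod_\alpha B_\alpha$.

The algebra $U\otimes_Z\operatorname{Frac}Z$ is a central division algebra over $\operatorname{Frac}Z$. Extending its scalars to the field $Z_\alpha\otimes_OK$ gives $Q=U_\alpha\otimes_OK$. So $Q$ is simple, say $Q=\mathrm{Mat}_r(\Delta)$ for a division algebra $\Delta$. If $e,e'\in Q$ are idempotents of ranks $m,m'$, then $\dim_KeQe'=mm'\dim_K\Delta$. Hence
$$\dim_K eQe'\cdot\dim_K Q=\dim_K Qe\cdot\dim_K Qe' .$$

Idempotents of $B_\alpha$ lift to $U_\alpha$, and the summands they cut out are free over $O$. So the same identity holds in $B_\alpha$:
$$\dim eB_\alpha e'\cdot\dim B_\alpha=\dim B_\alpha e\cdot\dim B_\alpha e'.$$
In particular $eB_\alpha e'\ne0$ for all nonzero idempotents $e,e'$, so $B_\alpha$ is a block. Since $eB_\alpha e'=\mathrm{Hom}(B_\alpha e,B_\alpha e')$, the theorem follows. ∎

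The proof also recovers the known bijection between the blocks of $u_\chi(L)$ and the maximal ideals of $Z$ over $\chi$ (cf. [BG]).

## 6. Proof of Theorem D

Assume $\chi=0$. Let $R^{\mathrm{pr}}$ be the Grothendieck group of projective $u(L)$-modules. We lift the Brauer character to an isomorphism $R^{\mathrm{pr}}\to H_c^*(\mathcal T)$.

### 6.1. Extending the eigenbundles

Let $\overline{\mathcal T}$ be the reduced closure of $\mathcal T$ in $\mathbb P(L\oplus k)$, with coordinates $[x:h]$. It is the scheme-theoretic closure of a $G$-stable subscheme, so it is $G$-stable. On it we have $x^{[p]}=h^{p-1}x$, and the boundary is $\partial=\{h=0\}$.

For a projective module $P$ put
$$\overline P_j=\ker\big(x-jh:\ P\otimes\mathcal O\to P\otimes\mathcal O(1)\big).$$
On $\partial$ these will be kernel bundles of the kind studied by Friedlander and Pevtsova [FP].

More generally, let $\mathcal M$ be a coherent sheaf with a map $y:\mathcal M\to\mathcal M(1)$ satisfying $y^p=h^{p-1}y$. Let $\Phi_j(\mathcal M)$ be the kernel of $x\otimes1+1\otimes y-jh$ on $P\otimes\mathcal M$.

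**Lemma 6.1.** *The functor $\Phi_j$ is exact, and it commutes with base change and with tensoring by coherent sheaves. The sheaf $\overline P_j$ is a vector bundle extending $P_j$, and $\overline P_j|_\partial$ is independent of $j$.*

*Proof.* Over $\mathcal T$, the functor is the image of a natural idempotent. Near a point of $\partial$, trivialize $\mathcal O(1)$ and regard $P\otimes\mathcal O$ as a module over $\mathcal A=\mathcal O[X]/(X^p-h^{p-1}X)$, with $X$ acting as $x$. At the point itself, $x\neq0$ and $x^{[p]}=0$, so $P$ is free over $k[x]/(x^p)$. By Nakayama's lemma and a comparison of ranks, $P\otimes\mathcal O$ is free over $\mathcal A$ nearby.

The operator $y'=y-jh$ also satisfies $y'^p=h^{p-1}y'$. Comparing coefficients shows that the kernel of $X+y'$ on $\mathcal A\otimes\mathcal M$ maps isomorphically to $\mathcal M$ by taking the coefficient of $X^{p-1}$. Thus locally $\Phi_j(\mathcal M)\cong\mathcal M^{\oplus\dim P/p}$, naturally in $\mathcal M$. All the assertions follow. ∎

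Put $\overline\beta(P)=\sum_j\zeta^j[\overline P_j]$. This class restricts to zero on $\partial$, so its Chern character comes from $H_c^*(\mathcal T)$.

The map $H_c^*(\mathcal T)\to H^*(\overline{\mathcal T})$ is injective. Indeed, its dual is restriction in Borel–Moore homology. That map is surjective, because by Proposition 4.1 the Borel–Moore homology of $\mathcal T$ is spanned by subvarieties, and these extend by closure. We obtain a well-defined linear map
$$\mathrm{Br}_c:R^{\mathrm{pr}}\to H_c^*(\mathcal T),$$
and the image of $\mathrm{Br}_c(P)$ in $H^*(\mathcal T)$ is $\mathrm{Br}(P)$.

### 6.2. The compactly supported character is bijective

**Proposition 6.2.** *$\mathrm{Br}_c$ is an isomorphism.*

*Proof.* Both spaces have dimension $s(L,0)$, so it suffices to prove injectivity. Write $\mathrm e$ for the Euler characteristic of coherent sheaves, and put
$$N=\{\pi\in R^{\mathrm{pr}}:\ \mathrm e(\overline\beta(\pi)\cdot[\mathcal F])=0\text{ for all coherent }\mathcal F\text{ on }\overline{\mathcal T}\}.$$
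By the Riemann–Roch theorem for singular varieties [Fu, §18.3], $\ker\mathrm{Br}_c\subseteq N$. We prove that $N=0$.

**Step 1: $N$ is an $R(L)$-submodule.** Let $M$ be a restricted module. The product $\prod_{i\in\mathbb F_p}(x-ih)$ kills $M\otimes\mathcal F$. The kernels of the partial products give an $x$-stable filtration, with quotients $\mathcal F_i$ on which $x$ acts as $ih$. By Lemma 6.1,
$$[\overline{(P\otimes M)}_j\otimes\mathcal F]=[\Phi_j(M\otimes\mathcal F)]=\sum_i[\overline P_{j-i}\otimes\mathcal F_i].$$
Hence $\overline\beta(P\otimes M)[\mathcal F]=\sum_i\zeta^i\,\overline\beta(P)[\mathcal F_i]$. The sheaves $\mathcal F_i$ do not depend on $P$, so $N$ is a submodule.

**Step 2: the simple submodules.** The pairing $(P,M)\mapsto\dim(P\otimes M)^G$ identifies $R^{\mathrm{pr}}$ with the dual of $R(L)$ as an $R(L)$-module. A simple submodule of this dual is spanned by an algebra homomorphism $R(L)\to\Lambda$. By Theorem A, these homomorphisms are the maps
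$$\phi_t(M)=\sum_i\zeta^i\dim\ker(t-i\,|\,M),\qquad t\in\mathcal T(k).$$

Fix $t$, and let $\mu=\mu_p$ act through $t:\mu_p\to G$. Give $k[G]$ the left regular action, and let $Q_i\subseteq k[G]$ be the weight $i$ space for right translation by $\mu$. The module $Q_i$ is projective, and $\dim(Q_i\otimes M)^G=\dim\ker(t-i\,|\,M)$. So $\phi_t$ corresponds to $\pi_t=\sum_i\zeta^i[Q_i]$. It remains to show that $\pi_t\notin N$.

If $t=0$, take for $\mathcal F$ the skyscraper sheaf at $0$, which gives $\mathrm e=|G|\ne0$. From now on let $t\ne0$. We show that $\mathrm e(\overline\beta(\pi_t))\ne0$.

**Step 3: a change of variables.** Let $\mathcal N_j=\overline{k[G]}_j$. Its sections are the functions $f(g,[x:h])$ on $G\times\overline{\mathcal T}$ that satisfy $\xi f=jhf$, where on the affine cone
$$(\xi f)(g,x,h)=\tfrac{d}{d\varepsilon}f\big((1-\varepsilon x)g,x,h\big).$$
There are two actions of $\mu$ on $\mathcal N_j$. The *right action* is $f(g,z)\mapsto f(gm,z)$, and its weight spaces are the bundles $\overline{(Q_i)}_j$. The *diagonal action* is $f(g,z)\mapsto f(m^{-1}g,m^{-1}z)$, and it covers the conjugation action on $\overline{\mathcal T}$.

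The involution $\iota(g,z)=(g^{-1},g^{-1}z)$ of $G\times\overline{\mathcal T}$ exchanges the two actions. It fixes $h$, and it takes $\xi$ to $-\xi$ because $[x,x]=0$. It is the identity on the underlying topological space. So it identifies $H^*(\mathcal N_j)$ under the right action with $H^*(\mathcal N_{-j})$ under the diagonal action. Writing $\phi_t$ also for the corresponding functional on virtual $\mu$-modules, we get
$$\mathrm e(\overline\beta(\pi_t))=\sum_j\zeta^{-j}\,\phi_t\big(R\Gamma(\overline{\mathcal T},\mathcal N_j)_{\mathrm{diag}}\big).\tag{1}$$

**Step 4: the fixed points.** Let $F\subseteq\overline{\mathcal T}$ be the reduced fixed locus of $\mu$. Localize at the character $1\mapsto\zeta$ of $X^*(\mu)=\mathbb F_p$. By (K2) and dévissage, $[\mathcal O_{\overline{\mathcal T}}]$ is the direct image of a class $\omega$ in the Grothendieck group of coherent sheaves on $F$. Let $\mathcal N_{j,i}$ be the weight $i$ subbundle of $\mathcal N_j|_F$. By the projection formula, (1) equals $\mathrm e(F,\gamma\cdot\omega)$, where
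$$\gamma=\sum_{i,j}\zeta^{i-j}[\mathcal N_{j,i}].$$

A point $[x:h]$ of $\overline{\mathcal T}$ lies in $F$ exactly when $(x,h)$ is a weight vector for $\mu$. This splits $F$ into three open and closed parts.

*(a) The weight is nonzero.* Here $h=0$. So $\mathcal N_{j,i}$ is independent of $j$, and $\gamma=0$.

*(b) The weight is zero and $x\in kt$.* The equation $x^{[p]}=h^{p-1}x$ shows that these are the points $at\in\mathcal T$ with $a\in\mathbb F_p$. They are isolated in $F$, because the tangent space $[at,L]$ has no vectors of weight zero. At $at$, the space $\mathcal N_{j,i}$ has dimension $|G|/p$ if $j=ai$, and is zero otherwise. So $\gamma=|G|$ at $t$, and $\gamma=0$ at the other points.

*(c) The weight is zero and $x,t$ are linearly independent.* They span a commutative restricted subbundle $\mathfrak a\subseteq L\otimes\mathcal O$ of rank two. The bundle $\mathcal N_{j,i}$ is dual to the quotient of $u(L)\otimes\mathcal O$ by the right ideal generated locally by $x+jh$ and $t+i$. For the PBW filtration on this quotient, the associated graded bundle is the $p$-truncated symmetric algebra of $(L\otimes\mathcal O)/\mathfrak a$. So $[\mathcal N_{j,i}]$ is independent of $i$ and $j$, and $\gamma=0$.

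Thus (1) equals $|G|\,\omega_t$, where $\omega_t\in\Lambda$ is the component of $\omega$ at the isolated point $t$. Pull the defining identity of $\omega$ back to the smooth point $t$. The Koszul complex gives $1=\omega_t\prod_w(1-\zeta^w)$, where $w$ runs over the weights of the cotangent space. Hence $\omega_t\neq0$, and $\pi_t\notin N$. ∎

*Proof of Theorem D.* The first assertion follows from Proposition 6.2 and §2. So the rank of the Cartan matrix of $u_\chi(L)$ equals the rank of $H_c^*(\mathcal T,\mathcal L_\chi)\to H^*(\mathcal T,\mathcal L_\chi)$. By Theorem C, the rank of the Cartan matrix is $b(L,\chi)$. Finally, each component $C$ is smooth and affine. So $H^i(C,\mathcal L_\chi)=0$ for $i>\dim C$, and $H_c^i(C,\mathcal L_\chi)=0$ for $i<\dim C$. ∎

## 7. Proof of Theorem E

The calculation in this section follows the Fourier transform approach of Springer and Kazhdan [Sp, Ka]. We arrange it so that it does not require centralizers to be Levi subgroups, which can fail in bad characteristic.

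Let $\mathbf B\supseteq\mathbf T$ be a Borel subgroup, with Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$. Put $\mathcal B=\mathbf G/\mathbf B$, $N=\dim\mathcal B$ and $X_*=X_*(\mathbf T)$. Let $\Phi$ be the root system.

### 7.1. The toral variety

Semisimple orbits in $\mathfrak g$ are closed, and each meets $\mathfrak t$ in a single $W$-orbit. For $t\in\mathfrak t$, the connected centralizer is reductive with roots $\{\alpha:d\alpha(t)=0\}$ [Bo, §§9, 11, 13]. The toral elements of $\mathfrak t$ form the group $X_*/pX_*$. Therefore
$$\mathcal T=\coprod_{t\in(X_*/pX_*)/W}O_t,\qquad O_t=\mathbf G\cdot t .$$

Fix such a $t$. Let $W_t$ be its stabilizer in $W$, let $\mathbf C$ be its centralizer in $\mathbf G$, and put $d=\dim O_t$.

The group $\mathbf C$ is connected. To see this, lift $t$ to $\tilde t\in X_*$. For $w\in W_t$, the element $(w\tilde t-\tilde t)/p$ lies in $X_*\cap\mathbb Q\Phi^\vee=\mathbb Z\Phi^\vee$. So $W_t$ is the image of the stabilizer of $\tilde t/p$ in the affine Weyl group. It is therefore generated by reflections $s_\alpha$ with $d\alpha(t)=0$, and these are represented in $\mathbf C^\circ$.

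Moreover,
$$H_c^d(O_t)\ne0.\tag{2}$$
Indeed, $\mathbf G/(\mathbf B\cap\mathbf C)$ has the cohomology of $\mathcal B$, which is nonzero in degree $2N$. It maps properly to $O_t$ with fibres of dimension $N-d/2$. By the Leray spectral sequence, whose coefficient sheaves are constant, $H^i(O_t)\neq0$ for some $i\ge d$. As $O_t$ is affine, $i=d$. Poincaré duality gives (2).

### 7.2. The Springer action

Let $\tilde{\mathfrak g}^*=\mathbf G\times^{\mathbf B}\mathfrak n^\perp$, with its natural maps $\pi:\tilde{\mathfrak g}^*\to\mathfrak g^*$ and $\nu:\tilde{\mathfrak g}^*\to\mathfrak t^*$. The fibre of $\pi$ over $\chi$ is $\mathcal B_\chi$. We check that Lusztig's construction of the Springer action [Lu] works for every $p$.

Coroots are primitive in $X_*$, so their differentials $h_\alpha$ are nonzero. Hence $\mathfrak t^*_{\mathrm{reg}}=\{\lambda:\lambda(h_\alpha)\ne0\text{ for all }\alpha\}$ is dense in $\mathfrak t^*$. Extend $\lambda\in\mathfrak t^*_{\mathrm{reg}}$ by zero on the root spaces. The unipotent radical of $\mathbf B$ then acts simply transitively on $\lambda+\mathfrak b^\perp$, so
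$$\nu^{-1}(\mathfrak t^*_{\mathrm{reg}})=\mathbf G/\mathbf T\times\mathfrak t^*_{\mathrm{reg}}.$$
The scheme $\mathcal B_\lambda$ is $\mathbf T$-stable and has zero tangent space at every $\mathbf T$-fixed point. It therefore consists of $|W|$ reduced points. Thus $\pi$ is a Galois $W$-cover over a dense open set $\mathfrak g^*_{\mathrm{rs}}$.

By the Bruhat decomposition, $\tilde{\mathfrak g}^*\times_{\mathfrak g^*}\tilde{\mathfrak g}^*$ is a union of $|W|$ irreducible pieces of dimension $\dim\mathfrak g$, each meeting the preimage of $\mathfrak g^*_{\mathrm{rs}}$. So $\pi$ is small, and $\pi_*\Lambda[\dim\mathfrak g]$ is the intermediate extension of its restriction to $\mathfrak g^*_{\mathrm{rs}}$. The deck action extends to it, and gives the Springer action on the stalks $H^*(\mathcal B_\chi)$. The action on $H^0(\mathcal B)$ is trivial.

### 7.3. The cohomology of an orbit

**Proposition 7.1.** *For all $\chi$ and $i$, there is an isomorphism $H_c^{d+i}(O_t,\mathcal L_\chi)\cong H^i(\mathcal B_\chi)^{W_t}$.*

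*Proof.* Let $\nu_t=\langle\nu,t\rangle:\tilde{\mathfrak g}^*\to\mathbb A^1$, and put $\mathcal K=\pi_*\nu_t^*\mathcal L[\dim\mathfrak g]$. By smallness, $\mathcal K$ is an intermediate extension from $\mathfrak g^*_{\mathrm{rs}}$. Over that set $\nu_t$ is $W_t$-invariant, so $W_t$ acts on $\mathcal K$.

*The stalks.* Factor $\pi$ through the image $\Sigma$ of $\pi'=(\pi,\nu_t):\tilde{\mathfrak g}^*\to\mathfrak g^*\times\mathbb A^1$. The map $\Sigma\to\mathfrak g^*$ is finite, and $\pi'$ is small. So the Springer action of $W_t$ comes from an action on $\pi'_*\Lambda$. Now $\mathcal K[-\dim\mathfrak g]$ is the direct image of $\pi'_*\Lambda\otimes\mathcal L$. At each of the finitely many points of $\Sigma$ over $\chi$, tensoring with $\mathcal L$ leaves the $W_t$-module unchanged. Hence
$$\mathcal H^{i-\dim\mathfrak g}(\mathcal K)_\chi\cong H^i(\mathcal B_\chi)\quad\text{as $W_t$-modules.}\tag{3}$$

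*The summand $\mathcal K^{W_t}$ is simple.* Its local system pulls back to $\bigoplus_{t'\in Wt}\nu_{t'}^*\mathcal L$ on $\mathbf G/\mathbf T\times\mathfrak t^*_{\mathrm{reg}}$. These rank one summands are pairwise nonisomorphic, and $W$ permutes them transitively.

*The Fourier transform.* Let $\mathrm{FT}$ be the Fourier–Deligne transform from $\mathfrak g$ to $\mathfrak g^*$. It is an equivalence that preserves perversity [La, §1]. Consider the proper map $\rho:\mathbf G\times^{\mathbf B}(t+\mathfrak n)\to\mathfrak g$, and put $\mathcal P=\rho_*\Lambda[2N]$. Integration along the affine spaces $t+\mathfrak n$ gives $\mathrm{FT}(\mathcal P)=\mathcal K$. So $\mathcal P$ is perverse, and it is semisimple by the decomposition theorem.

The projective variety $\rho^{-1}(t)$ contains $\mathbf C/(\mathbf B\cap\mathbf C)$, which has dimension $N-d/2$. So $\mathcal H^{-d}(\mathcal P)$ is nonzero along the $d$-dimensional orbit $O_t$. By the support condition for intersection complexes, $\mathcal P$ has a simple summand whose support is exactly $O_t$. Its local system is constant, because $\mathbf C$ is connected. Thus $\mathrm{FT}(\Lambda_{O_t}[d])$ is a simple summand of $\mathcal K$.

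By (3), $\mathcal H^{-\dim\mathfrak g}(\mathcal K)_0=H^0(\mathcal B)$ is one-dimensional and $W_t$-invariant. So $\mathcal K^{W_t}$ is the only simple summand of $\mathcal K$ with a nonzero stalk at $0$ in this degree. By (2), $\mathrm{FT}(\Lambda_{O_t}[d])$ has such a stalk. Therefore $\mathrm{FT}(\Lambda_{O_t}[d])\cong\mathcal K^{W_t}$. Taking stalks at $\chi$ proves the proposition. ∎

### 7.4. Counting

Theorem A and Proposition 7.1 give
$$s(\mathfrak g,\chi)=\sum_{t\in(X_*/pX_*)/W}\dim H^*(\mathcal B_\chi)^{W_t}=\dim\big(H^*(\mathcal B_\chi)\otimes\Lambda[X_*/pX_*]\big)^W .$$
An element $w$ has $p^{\dim\mathfrak t^w}$ fixed points on $X_*/pX_*$. This proves the first assertion of Theorem E.

Now suppose $\chi(\mathfrak b)=0$. Let $r$ be the number of $W$-orbits on $X_*/pX_*$. By Brauer's permutation lemma, $r$ is also the number of orbits on the dual group $X^*(\mathbf T)/pX^*(\mathbf T)$.

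*Upper bound.* We first show that $\mathcal B_\chi$ is connected. Given $\mathbf B'\in\mathcal B_\chi$, choose a maximal torus in $\mathbf B\cap\mathbf B'$. Then $\chi$ vanishes on $\mathfrak b+\mathfrak b'$. Join $\mathbf B$ to $\mathbf B'$ by a minimal gallery of Borel subgroups containing this torus. Their Lie algebras all lie in $\mathfrak b+\mathfrak b'$. So $\chi$ kills the minimal parabolic subalgebra spanned by any two consecutive ones, and the corresponding projective lines lie in $\mathcal B_\chi$. This proves connectedness.

By Proposition 7.1, $H_c^d(O_t,\mathcal L_\chi)$ is then one-dimensional for each orbit. Theorem D gives $b(\mathfrak g,\chi)\le r$.

*Lower bound.* The blocks of $u(\mathfrak g)$ correspond to the orbits of the dot action of $W$ on $X^*(\mathbf T)/pX^*(\mathbf T)$ [Ja, II.9.22]. Since the derived group is simply connected, the dot action is conjugate to the linear action by a translation. So $b(\mathfrak g,0)=r$.

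In the notation of §5, choose $z\in Z$ taking distinct values at the $r$ maximal ideals over $0$. Let $g\in Z_p[X]$ be its minimal polynomial. The ring $Z$ is integral over $Z_p[z]\cong Z_p[X]/(g)$. So for each $\lambda\in\mathfrak g^*$, the values of $z$ over $\lambda$ are exactly the roots of the specialization $g_\lambda$. Hence $b(\mathfrak g,\lambda)\ge r$ on a neighbourhood of $0$.

Since $\chi(\mathfrak b)=0$, the closure of the $\mathbf T$-orbit of $\chi$ contains $0$. The function $b(\mathfrak g,\cdot)$ is constant on this orbit, so $b(\mathfrak g,\chi)\ge r$. This completes the proof of Theorem E. ∎
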